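\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\S}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\area}{\operatorname{area}}
\theoremstyle{plain}
\newtheorem{maintheorem}{Main Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}
\newtheorem*{claim1}{Claim 1}
\newtheorem*{claim2}{Claim 2}
\newtheorem*{claim3}{Claim 3}

\title[Thurston theory with infinitely many singular values]{Thurston theory for meromorphic maps with infinitely many singular values}
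\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Thurston-type characterization for transcendental maps whose postsingular set may be infinite and unbounded. A topological map marked by the vertices of an infinite planar graph of bounded degree is realized by a meromorphic function of bounded geometry if and only if it satisfies a combinatorial energy inequality and the random walk on the graph is recurrent. The realization is unique, and Thurston's algorithm converges to it. For the critically fixed map defined by such a graph, recurrence alone decides whether any meromorphic realization exists. This realization is a limit of critically fixed rational maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Which topological dynamical systems on the plane come from holomorphic ones? For postcritically finite branched covers of the sphere, W.~Thurston's theorem \cite{DH} gives the answer. Its extension to transcendental maps began with the exponential family \cite{HSS}. Mukundan, Prochorov and Reinke \cite{MPR} set up the theory for general \emph{postsingularly finite} entire maps and approximated these maps dynamically by polynomials. Van Strien \cite{vS} has now shown that such a map of parabolic type is realized exactly when it has no Levy cycle, and a meromorphic version has been announced (see \cite[Section~1]{DD}). These results concern finitely many marked points, and hence a Teichm\"uller space of finite dimension.

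Less is known when the postsingular set is infinite. Cui and Tan \cite{CT} and Zhang and Jiang \cite{ZJ} allow critical orbits of rational maps to converge to attracting cycles. Bogdanov \cite{Bo} allows finitely many singular values to escape. Drach and Dudko \cite{DD} realize Yoccoz combinatorics for a class of entire maps of finite order, which may have infinitely many singular values but have bounded postsingular sets. Bishop and Lazebnik \cite{BL} prescribe the dynamics on a discrete postsingular set, but not the topological class of the map.

A typical meromorphic function, however, has an unbounded set of singular values, and here two difficulties appear. The Teichm\"uller space has infinite dimension. Also, the classical \emph{type problem} no longer separates from the dynamics. In \cite{MPR,vS} parabolicity can be assumed in advance, since it does not depend on the positions of finitely many singular values. With infinitely many singular values it does depend on their positions, and these are the unknowns of the problem. In this paper we solve the realization problem in this setting for maps of bounded geometry, with a combinatorial criterion that includes the type.

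\subsection{Main results}
A \emph{cellulation} $G$ is a tiling of $\R^2$ by topological polygons, with bounded vertex degrees and bounded numbers of sides. Let $V$ be its vertex set and $\Gamma$ its dual graph. A \emph{Thurston map over $G$} is a map $F\colon\R^2\to\S^2=\R^2\cup\{\infty\}$ with $F(V)\subset V$ which, over $\R^2$, is a covering branched only over $V$, with bounded local degrees (Definition \ref{def:thurston}). Orbits in $V$ may be infinite. Nothing is assumed about the type or the growth of $F$.

The graph $F^{-n}(\Gamma)$ can be homotoped into $\Gamma$ in the complement of $V$. The \emph{energy} $\E_n(F)\in[0,\infty]$ measures how much its edges have to be stretched in the process (Definition \ref{def:energy}). It depends only on the combinatorics of $F$.

A realization $g$ of $F$ has \emph{bounded geometry} if the marked points lie in disjoint conformal disks, each mapped well inside the next one, and adjacent disks are a bounded hyperbolic distance apart (Definition \ref{def:realization}). This plays the role of hyperbolicity for rational maps.

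\begin{maintheorem}\label{thm:A}
For a Thurston map $F$ over a cellulation $G$, the following are equivalent:
\begin{enumerate}
\item $F$ is realized by a meromorphic function $g\colon\C\to\Ch$ of bounded geometry;
\item the simple random walk on $G$ is recurrent, $\E_1(F)<\infty$, and $\E_n(F)<1$ for some $n\geq1$;
\item the simple random walk on $G$ is recurrent, and $\E_n(F)\leq C\lambda^n$ for some $C>0$, some $\lambda<1$ and all $n\geq 1$.
\end{enumerate}
In this case the realization of bounded geometry is unique up to affine conjugacy. Thurston's algorithm, started from the polygonal structure of $G$, converges to it.
\end{maintheorem}

The energy condition is adapted from D.~Thurston's positive characterization of hyperbolic rational maps \cite{T}. The idea of testing realizability by maps between elastic graphs is his. Our proof uses neither that theorem nor W.~Thurston's. Recurrence has no counterpart for finite marked sets, and the next result shows that it is an independent obstruction.

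Every cellulation $G$ defines a map $F_G$ by \emph{blowing up} its edges, in the sense of Pilgrim and Tan \cite{PT}. The critical points of $F_G$ are the vertices of $G$, and all of them are fixed. For a finite connected graph the blow-up is always equivalent to a rational map, and all critically fixed rational maps arise in this way \cite{CGNPP,Hl}. For infinite graphs the answer is different, and we need no hypothesis on the realizing function.

\begin{maintheorem}\label{thm:B}
Let $G$ be a cellulation. Then $F_G$ is realized by a meromorphic function on $\C$ if and only if the simple random walk on $G$ is recurrent. This function is unique up to affine conjugacy.
\end{maintheorem}

For instance, every rhombic Penrose tiling determines a critically fixed meromorphic function, while the triangulation with all degrees equal to $7$ does not. Main Theorem \ref{thm:B} is a dynamical counterpart of the theorem of He and Schramm \cite{HS} that a triangulation of bounded degree has a circle packing filling the plane if and only if it is recurrent. For finite graphs, a link between circle packings and critically fixed anti-rational maps is known \cite{LLM}.

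Finally, the dynamical approximations of \cite{MPR} persist for these maps, although their postsingular sets are infinite.

\begin{maintheorem}\label{thm:C}
Each function $g$ from Main Theorem \ref{thm:B} is a locally uniform limit of critically fixed rational maps $g_j$. Every critical point of $g$ is a limit of critical points of the $g_j$ with the same local degree.
\end{maintheorem}

Two limitations should be stated. Main Theorem \ref{thm:A} says nothing about realizations of unbounded geometry. We also do not show that the energy condition is equivalent to the absence of multicurve obstructions, as it is for hyperbolic maps of finite degree.

The proof measures a complex structure by the Dirichlet energy of a map onto $\Gamma$, separately over each edge. Pulling back by $F^n$ multiplies the largest of these energies by roughly $\E_n(F)$ and adds a constant. All errors are local, so the resulting bounds do not depend on the number of marked points. They make each surface in the iteration uniformly quasiconformal to a polygonal model, whose type is that of the random walk. An area estimate then replaces contraction on compact subsets of Teichm\"uller space.

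\subsection{Organization of the paper}
Section \ref{sec:background} contains the definitions. Section \ref{sec:geometry} studies complex structures of bounded geometry, and Section \ref{sec:bounds} establishes the a priori bounds. We prove Main Theorem \ref{thm:A} in Section \ref{sec:realization}, and Main Theorems \ref{thm:B} and \ref{thm:C} in Section \ref{sec:fixed}.

\section{Background}\label{sec:background}

\subsection{Notation and basic concepts}
We write $\D_r=\{|z|<r\}$, $\D=\D_1$ and $\D^*=\D\setminus\{0\}$. All homeomorphisms preserve orientation, and those of $\R^2$ are extended to fix $\infty$. Isotopies are relative to the marked set $V$, a closed discrete subset of $\R^2$. A simply connected Riemann surface is \emph{parabolic} if it is isomorphic to $\C$. We use the following standard facts.

\begin{enumerate}
\item[(F1)] A homeomorphism that fixes $V$ and the homotopy class of every simple closed curve in $\R^2\setminus V$ is isotopic to the identity \cite{Ep,HMV}.
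\item[(F2)] The $K$-quasiconformal embeddings of a plane domain into $\Ch$, normalized at three points, form a compact family. If their Beltrami coefficients tend to zero in measure, every limit is conformal \cite{LV}. A $K$-quasiconformal self-map of $\D$ is a hyperbolic quasi-isometry, with constants depending only on $K$.
\item[(F3)] On a hyperbolic surface, the horodisks of boundary length $2$ at the cusps are embedded and disjoint. A simple complete geodesic meets a horodisk of boundary length $1$ only along an end that runs into the cusp.
\item[(F4)] On a hyperbolic surface without Green's function, the geodesic flow is ergodic and conservative (Hopf--Tsuji--Sullivan; see \cite{Ni}). Hence, for almost every $\xi\in\partial\D$, each geodesic ray ending at $\xi$ projects to a ray that visits any given open set at arbitrarily large times. This applies to $\C\setminus V$.
\end{enumerate}

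\subsection{Planar embedded graphs}\label{subsec:graphs}
A \emph{cellulation} is a connected locally finite graph $G\subset\R^2$ whose faces are bounded Jordan domains with at least three sides, and whose vertex degrees and face sizes are at most some $\Delta$. All constants below may depend on $\Delta$. We give the edges of the dual graph $\Gamma$ unit length and write $e^*$ for the edge dual to $e$. Each $v\in V$ is surrounded by a cycle $\partial_v$ of $\Gamma$, and $\Gamma$ is a deformation retract of $\R^2\setminus V$.

Making each face a regular Euclidean polygon with unit sides defines a complex structure $M$ on $\R^2$, the \emph{polygonal structure}. In it, $\Gamma$ joins the centers of the faces to the midpoints of their sides. The surface $M$ is roughly isometric to both $G$ and $\Gamma$. Therefore \cite{Ka}
\begin{equation}\label{eq:type}
M\text{ is parabolic}\iff G\text{ is recurrent}\iff\Gamma\text{ is recurrent}.
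\end{equation}

\subsection{Thurston maps over a cellulation}
As in \cite{MPR}, a map is \emph{topologically holomorphic} if it is locally modelled on $z\mapsto z^k$.

\begin{definition}\label{def:thurston}
A \emph{Thurston map over $G$} is a topologically holomorphic map $F\colon\R^2\to\S^2$ with $F(V)\subset V$, whose finite critical values lie in $V$, and with the following property. If a closed Jordan disk $D\subset\R^2$ meets $V$ at most in one interior point, then every component of $F^{-1}(D)$ is a closed Jordan disk, on which $F$ is modelled on $z\mapsto z^k$ with $k\leq\Delta$.
\end{definition}

The set $\Omega_n$ of points with $F(x),\dots,F^n(x)\in\R^2$ has closed countable complement, and $F^n\colon\Omega_n\to\R^2$ is a branched covering. Put $\Gamma_n=F^{-n}(\Gamma)$, again with edges of unit length. Each $x\in F^{-n}(V)$ is surrounded by a cycle $\partial_x$ of $\Gamma_n$ of length at most $\Delta^{n+1}$.

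If a homeomorphism $h$ is isotopic to the identity, then the isotopy lifts to $\R^2\setminus F^{-1}(V\cup\{\infty\})$. It extends over the missing points because $F$ is a power map near each of them. So there is a \emph{lift} $\widehat h$, isotopic to the identity, with $F\circ\widehat h=h\circ F$. We call a map $F\circ h$ \emph{isotopic} to $F$.

\begin{definition}\label{def:energy}
A \emph{projection} is a continuous map $\pi\colon\Gamma_n\to\Gamma$ such that
\begin{itemize}
\item $\pi$ is homotopic in $\R^2\setminus V$ to the inclusion of $\Gamma_n$;
\item the preimage of each finite subgraph is bounded in $\R^2$;
\item each edge $a$ of $\Gamma_n$ is mapped at constant speed to a path of finite length $|\pi(a)|$.
\end{itemize}
For an edge $c$ of $\Gamma$, let $A(c)$ be the set of edges $a$ for which $\pi(a)$ meets the interior of $c$. We set
\[
\E(\pi)=\sup_c\sum_{a\in A(c)}|\pi(a)|^2,\qquad \E_n(F)=\inf_\pi\E(\pi).
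\]
\end{definition}

Note that $|\pi(a)|^2\leq\E(\pi)$ for every $a$. By lifting, $\E_n(F)$ depends only on the isotopy class of $F$.

\subsection{Framed surfaces and the Thurston pullback}
A \emph{framed surface} $X$ is a complex structure on $\R^2$ together with conformal embeddings $\beta_v\colon\D\to X$, $v\in V$, that have disjoint images and satisfy $\beta_v(0)=v$. We write $D_v(r)=\beta_v(\D_r)$. Hyperbolic lengths always refer to $X\setminus V$.

If $X$ is parabolic, then the disks $D_v(1/2)$ form a locally finite family. Otherwise, by Koebe's theorem, there would be disjoint round disks of arbitrarily large radii centered in a fixed compact subset of $\C$.

Let $e$ be an edge of $G$ with endpoints $v,w$. A lift of $e$ to the universal cover of $X\setminus V$ ends in lifts of $D_v(1/2)$ and $D_w(1/2)$. Let $\ell_X(e)$ be the hyperbolic distance between these two lifts. We call $X$ \emph{$L$-bounded} if $\ell_X(e)\leq L$ for all $e$, and \emph{bounded} if this holds for some $L$.

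We frame $M$ so that $D_v(1)$ is the metric disk of radius $1/4$ about $v$. Off the disks $D_v(r)$, the flat and hyperbolic metrics of $M$ are comparable, with constants depending on $r$. One inequality is the Schwarz lemma. For the other, embed $M$ in $\Ch$, send three vertices of a given face to $0,1,\infty$, and compare with $\C\setminus\{0,1\}$, using (F2) on a neighborhood of the face. In particular, $M$ is bounded.

\begin{definition}\label{def:realization}
A meromorphic function $g\colon\C\to\Ch$ \emph{realizes} $F$ if $\varphi\circ F=g\circ\psi$ for some isotopic homeomorphisms $\varphi,\psi\colon\R^2\to\C$. Then $f=\varphi^{-1}\circ g\circ\varphi$ is isotopic to $F$ and holomorphic for the structure $X$ defined by $\varphi$. The realization has \emph{bounded geometry} if $X$ has a frame for which it is bounded and
\begin{equation}\label{eq:trap}
f(D_v(1))\subset D_{F(v)}(1/2)\qquad\text{for all }v\in V.
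\end{equation}
\end{definition}

If $X$ is parabolic, then $X\cup\{\infty\}$ is a Riemann sphere. The \emph{pullback} $F^*X$ is the structure for which $F\colon F^*X\to X\cup\{\infty\}$ is holomorphic. We frame it by charts $\beta'_v$ with
\begin{equation}\label{eq:frame}
F\circ\beta'_v(z)=\beta_{F(v)}(z^k/2),\qquad k=\deg(F,v).
\end{equation}
These charts are unique up to rotation. \emph{Thurston's algorithm} is the sequence $X_0=M$, $X_{j+1}=F^*X_j$. It can be continued only while the surfaces are parabolic.

A \emph{$(K,r)$-map} $h\colon X\to X'$ of framed surfaces is a $K$-quasiconformal homeomorphism, isotopic to the identity, which in the charts $\beta_v,\beta_v'$ is a rotation of $\D_r$ for every $v$. By \eqref{eq:frame}, a $(K,r)$-map of parabolic surfaces lifts to a $(K,\min(1,2r))$-map $F^*X\to F^*X'$.

\section{Surfaces of bounded geometry}\label{sec:geometry}

\subsection{Quasiconformal models}\label{subsec:models}
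We first compare the disks of a frame with horodisks. Let $\D^*\to X\setminus V$ be the covering associated with a small loop around $v$. The chart $\beta_v$ lifts to a univalent self-map of $\D$ fixing $0$. Let $s_v\leq1$ be the modulus of its derivative at $0$. By the theorems of Koebe and Schwarz, the image of $\D_{1/2}$ contains the disk of radius $2s_v/9$ and lies in the disk of radius $\min(2s_v,1/2)$. We call the corresponding horodisks \emph{inner} and \emph{outer}. The hyperbolic distance between their boundaries is at most $\log(1+\log9/\log2)<2$.

\begin{proposition}\label{prop:model}
If $X$ and $X'$ are $L$-bounded, there is a $(K,r)$-map $X\to X'$ that is $K$-bi-Lipschitz for the hyperbolic metrics, with $K$ and $r$ depending only on $L$. Conversely, the image of an $L$-bounded surface under a $(K,r)$-map is $L'$-bounded, with $L'$ depending only on $L,K,r$.
\end{proposition}

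\begin{proof}
The converse follows from (F2), since every point of $\partial D_v(1/2)$ is a bounded distance from $D_v(r)$.

Let $X$ be $L$-bounded, and let $H_v$ be the horodisk at $v$ of boundary length $1$. For an edge $e$ from $v$ to $w$, let $t(e)$ be the length of its geodesic representative between $H_v$ and $H_w$. By (F3), $t(e)\geq2\log2$. The signed distance from the inner horocycle out to $\partial H_v$ is
\[
d_v=\log\frac{\log(9/(2s_v))}{2\pi}>-2,
\]
and $t(e)+d_v+d_w\leq\ell_X(e)+4$. Hence $t(e)$ is bounded above and $s_v$ is bounded below, in terms of $L$.

Triangulate each face of $G$ by diagonals. Between the horodisks, a diagonal is homotopic to a concatenation of at most $\Delta$ truncated geodesic sides and $\Delta$ horocyclic arcs of length at most $1$. So $t$ is bounded on the diagonals too. Straighten all the triangles to ideal triangles. Removing the horodisks turns them into hexagons, each determined by the three values of $t$ on its sides. These hexagons therefore belong to a compact family. It follows that the surface glued from the ideal triangles is complete. Its natural local isometry to $X\setminus V$ is thus a covering. It induces an isomorphism of fundamental groups, so the triangles tile $X\setminus V$.

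Do the same for $X'$. Map corresponding hexagons to each other by uniformly bi-Lipschitz maps that have constant speed on each side. Identify $H_v$ with $\{\operatorname{Im}\zeta>1\}/\Z$ in both surfaces. The boundary map is uniformly bi-Lipschitz, and we interpolate linearly between it and the identity at height $2$.

In these coordinates $\beta'_v\circ\beta_v^{-1}$ has the form $\zeta+b_v+o(1)$ as $\operatorname{Im}\zeta\to\infty$. The constant $b_v$ is bounded modulo $\Z$, because $s_v$ and $s'_v$ are bounded below. The error term is uniform by Koebe's theorem. A second interpolation, at bounded height, makes our map equal to $\beta'_v\circ\beta_v^{-1}$ on some $D_v(r)$. By (F1), the resulting homeomorphism is isotopic to the identity.
\end{proof}

\subsection{Decay of area}
For a parabolic framed surface $X$ and $v\in V$, identify $X\cup\{\infty\}$ with $\Ch$ so that $\beta_v(z)=1/z+O(z)$. We call this the \emph{$v$-coordinate} and write $\area_v$ for Euclidean area in it.

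\begin{proposition}\label{prop:area}
Let $X_0,\dots,X_j$ be parabolic framed surfaces, each the image of $M$ under a $(K,r)$-map. Let $f_i\colon X_{i+1}\to X_i\cup\{\infty\}$ be holomorphic maps, isotopic to $F$ and satisfying \eqref{eq:trap}. Put
\[
Z_j=(f_0\circ\dots\circ f_{j-1})^{-1}\Big(X_0\setminus\bigcup_wD_w(r/2)\Big)\subset X_j.
\]
Then $\area_v(Z_j)\leq C\lambda^j$ for all $v\in V$, where $C$ and $\lambda<1$ depend only on $K$ and $r$.
\end{proposition}

\begin{proof}
Let $W_i\subset X_j$ consist of the points whose image in $X_{j-i}$ is defined and lies outside all the disks $D_w(r/2)$. The Schwarz lemma gives $f_i(D_w(r))\subset D_{F(w)}(r/2)$. Hence $W_0\supset W_1\supset\dots\supset W_j=Z_j$. By Koebe's theorem, $\area_v(W_0)\leq C$.

A \emph{cell} is a closed face of $M$ with the disks $D_w(r/2)$ removed. For each cell $Q$, choose a simply connected neighborhood $U\subset M\setminus V$, and a disk $B\subset Q$ contained in some $D_w(r)$. We can do this so that the triples $(U,Q,B)$ have finitely many isometry types. By (F2), there is $c>0$ such that $\area h(B)\geq c\cdot\area h(Q)$ for every $K$-quasiconformal embedding $h\colon U\to\C$.

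Take for $h$ the given map $M\to X_{j-i}$, followed by an inverse branch of $f_{j-i}\circ\dots\circ f_{j-1}$. These branches are univalent on the image of $U$. They omit $v$, since $V$ is forward invariant, so $h$ maps into $\C$ in the $v$-coordinate. The sets $h(Q)$ tile $W_i$ up to measure zero, and for $i<j$ the sets $h(B)$ miss $W_{i+1}$. Therefore $\area_v(W_{i+1})\leq(1-c)\area_v(W_i)$.
\end{proof}

\section{A priori bounds}\label{sec:bounds}

\subsection{Admissible maps}
For a framed surface $X$, put $X^\circ=X\setminus\bigcup_vD_v(1/2)$.

\begin{definition}
A map $u\colon X^\circ\setminus S\to\Gamma$ is \emph{admissible} if
\begin{itemize}
\item $S$ is a closed countable set that misses the circles $\partial D_v(1/2)$;
\item $u$ is locally Lipschitz and homotopic in $\R^2\setminus V$ to the inclusion;
\item on each circle $\partial D_v(1/2)$, the map $u$ runs once around $\partial_v$, at constant speed in the chart $\beta_v$.
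\end{itemize}
Its \emph{energy over an edge} $c$ of $\Gamma$ is the conformally invariant integral
\[
I_c(u)=\int_{u^{-1}(\operatorname{int}c)}|\nabla u|^2.
\]
\end{definition}

The set $S$ is there to accommodate poles of iterates. We fix a retraction $u_M\colon M\setminus V\to\Gamma$ that preserves each closed face of $\Gamma$, is admissible on $M^\circ$, and is uniformly Lipschitz off the disks $D_v(r)$ for each $r>0$. It exists because these faces have finitely many isometry types. Clearly $\sup_cI_c(u_M)<\infty$.

\begin{lemma}\label{lem:length}
If $X$ is parabolic and $u$ is admissible, then $\ell_X(e)\leq4I_{e^*}(u)+4$ for every edge $e$ of $G$.
\end{lemma}

\begin{proof}
Represent the universal cover of $X\setminus V$ as a horizontal strip of height $\pi$, whose two ends are the endpoints of a lift $\widetilde e$ of $e$. The preimage of $\Gamma$ is a tree. Lifting the homotopy from the inclusion to $u$ gives an equivariant lift of $u$ with values in this tree. Compose this lift with the nearest point projection onto the edge dual to $\widetilde e$, identified with $[0,1]$. The resulting function $y$ has Dirichlet integral $I_{e^*}(u)$.

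Consider a lift of a disk $D_x(1/2)$, other than the two in which $\widetilde e$ ends. Its boundary is mapped to the line of the tree that surrounds its cusp, and this line lies on one side of $\widetilde e$. So $y$ is constant on that boundary. The constant is $0$ for cusps on one boundary line of the strip and $1$ for cusps on the other. Extend $y$ to the lifted disks by these constants.

Let $d$ be the distance between the outer horodisks at the two ends of $\widetilde e$. The vertical crosscuts that separate these horodisks fill a rectangle of length $d$. Almost every such crosscut avoids the lift of $S$. By (F4), for almost every crosscut, both of its ends enter lifted disks whose cusps tend to the respective endpoint. So $y$ takes both values $0$ and $1$ on it. The Cauchy--Schwarz inequality gives $I_{e^*}(u)\geq d/\pi$. Finally, $\ell_X(e)\leq d+4$ by Section \ref{subsec:models}.
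\end{proof}

\subsection{Pulling back admissible maps}
The next estimate is the source of all our bounds.

\begin{proposition}\label{prop:pullback}
Let $X$ be a framed surface whose $n$-th pullback $X'$ is defined. Let $u$ be admissible on $X$, and let $\pi\colon\Gamma_n\to\Gamma$ be a projection of finite energy. Then there is an admissible map $u'$ on $X'$ such that, for every edge $c$ of $\Gamma$,
\begin{equation}\label{eq:pullback}
I_c(u')\leq\sum_{a\in A(c)}|\pi(a)|^2\,I_{F^n(a)}(u)+C.
\end{equation}
The constant $C$ depends only on $\Delta$, $n$ and $\E(\pi)$.
\end{proposition}

\begin{proof}
Lift the homotopy from the inclusion to $u$ under $F^n$. This gives a map
\[
\widetilde u\colon F^{-n}(X^\circ\setminus S)\to\Gamma_n,\qquad F^n\circ\widetilde u=u\circ F^n.
\]
For each edge $a$ of $\Gamma_n$, the map $F^n$ sends $\widetilde u^{-1}(\operatorname{int}a)$ conformally and bijectively onto $u^{-1}(\operatorname{int}F^n(a))$. So the energy of $\widetilde u$ over $a$ equals $I_{F^n(a)}(u)$. Define $u'=\pi\circ\widetilde u$ on the domain of $\widetilde u$. Its energy over $c$ is at most the sum in \eqref{eq:pullback}. The new exceptional set is $F^{-n}(S)\cup(\R^2\setminus\Omega_n)$.

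It remains to extend $u'$ into the components $B_x$ of the sets $F^{-n}(D_w(1/2))$, where $x\in F^{-n}(V)$ is the center of $B_x$. Each $B_x$ is a round disk in a coordinate in which $F^n$ is a monomial. On its boundary, $\widetilde u$ runs around $\partial_x$ at constant speed. So the loop $u'|\partial B_x$ has length and Lipschitz constant at most
\[
C\,m_x,\qquad\text{where }m_x=\max_{a\subset\partial_x}|\pi(a)|\leq\E(\pi)^{1/2}.
\]

Suppose that $x\notin V$. Then this loop is contractible in $\Gamma$. Lift it to the universal covering tree and cone it off along geodesics to one of its points. This extends $u'$ over $B_x$ with energy at most $Cm_x^2$, without enlarging the image. If the image meets $c$, then $\pi$ maps every edge of $\partial_x$ to within a bounded distance of $c$. Only boundedly many edges $c'$ of $\Gamma$ lie within this distance, and every edge of $\Gamma_n$ belongs to at most two cycles $\partial_x$. The total contribution of these disks to $I_c(u')$ is therefore at most
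\[
C\sum_{c'}\sum_{a\in A(c')}|\pi(a)|^2\leq C\,\E(\pi).
\]

Suppose that $x\in V$. By \eqref{eq:frame}, the chart of $X'$ at $x$ extends to identify $B_x$ with $\D_\rho$, where $1\leq\rho\leq2^n$. The loop $u'|\partial B_x$ has bounded length and is freely homotopic in $\Gamma$ to $\partial_x$. Its lift to the tree stays a bounded distance from a suitable constant speed parametrization of the line covering $\partial_x$. Interpolating along geodesics extends $u'$ over the annulus $\{1/2\leq|z|\leq\rho\}$, with the required values on the inner circle. This extension has bounded energy, and its image stays a bounded distance from $\partial_x$. So only boundedly many such annuli contribute to a given edge $c$.

Finally, $\pi\circ\widetilde u$ is homotopic in $\R^2\setminus V$ to the inclusion. The fundamental group of its domain surjects onto that of the domain of $u'$, and $\R^2\setminus V$ is aspherical. Hence $u'$ is homotopic to the inclusion as well.
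\end{proof}

\subsection{The type of the first pullback}

\begin{proposition}\label{prop:first}
If $G$ is recurrent and $\E_1(F)<\infty$, then $F^*M$ is parabolic and bounded.
\end{proposition}

\begin{proof}
By \eqref{eq:type}, $M$ is parabolic, so $X'=F^*M$ is defined. Apply Proposition \ref{prop:pullback} to $u_M$ and a projection $\pi\colon\Gamma_1\to\Gamma$ of finite energy. We obtain an admissible map $u'$ with $R=\sup_cI_c(u')<\infty$, whose exceptional set consists of the poles of $F$.

The lift of $u_M$ preserves each closed face of $\Gamma_1$. So on the face bounded by $\partial_x$, the values of $u'$ stay a bounded distance from $\pi(\partial_x)$, whose diameter is also bounded. Since $\pi$ is a projection, it follows that the preimage under $u'$ of a finite subgraph is bounded in $\R^2$.

Fix $v\in V$ and $\varepsilon>0$. As $\Gamma$ is recurrent, it carries a finitely supported function $y$, linear on the edges and equal to $1$ on $\partial_v$, such that $\sum_c|y'(c)|^2<\varepsilon$. The function $y\circ u'$ has Dirichlet integral at most $R\varepsilon$. Extend it to each disk $D_w(1/2)$ by radial interpolation to its mean value on the boundary. This adds at most $C\sum_{c\subset\partial_w}|y'(c)|^2$ for each $w$, and at most $C\varepsilon$ in total.

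The poles are isolated, so they are removable for bounded functions of finite energy. We have thus found compactly supported functions on $X'$ that equal $1$ on $D_v(1/2)$ and have arbitrarily small energy. Hence $X'$ is parabolic. Now Lemma \ref{lem:length} shows that it is bounded.
\end{proof}

\section{Realization of Thurston maps}\label{sec:realization}

In Main Theorem \ref{thm:A}, (3) clearly implies (2). We prove that (1) implies (3), then uniqueness, and then that (2) implies (1).

\subsection{Necessity}

\begin{proposition}\label{prop:necessity}
If $F$ has a realization of bounded geometry, then $G$ is recurrent and $\E_n(F)\leq C\lambda^n$ for some $\lambda<1$.
\end{proposition}

\begin{proof}
Let $X$ and $f$ be as in Definition \ref{def:realization}, and let $\chi\colon M\to X$ be a bi-Lipschitz $(K,r)$-map from Proposition \ref{prop:model}. Then $M$ is parabolic, so $G$ is recurrent by \eqref{eq:type}.

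Put $\Gamma'=\chi(\Gamma)$. By lifting, a homeomorphism isotopic to the identity carries $\Gamma_n$ onto $\Gamma_n'=f^{-n}(\Gamma')$, and we identify these two graphs. The graph $\Gamma'_n$ avoids the disks $D_v(r)$, because $\Gamma'$ does and their union is forward invariant. Let $\pi$ be the restriction of $u_M\circ\chi^{-1}$ to $\Gamma'_n$, reparametrized with constant speed on each edge. This is a projection, and $|\pi(a)|$ is at most a constant times the hyperbolic length of $a$. By the Schwarz lemma, that length is at most the length of $f^n(a)$, which is bounded.

Fix an edge $e$ of $G$ and an endpoint $v$ of $e$. Each point of an edge $a\in A(e^*)$ is joined to $\partial D_v(r)$ by a path of bounded length that avoids all the disks $D_w(r)$. The injectivity radius is bounded below along such paths. By Koebe's theorem, the hyperbolic metric on $a$ is therefore comparable to the Euclidean metric of the $v$-coordinate.

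Take the flat disks of radius $1/10$ about the midpoints of the edges of $\Gamma$ in $M$. They are disjoint and miss the frame. Let $B_a$ be the pullback along $a$, under $f^n$, of the $\chi$-image of the appropriate disk. The inverse branch is univalent on a neighborhood of definite size of $f^n(a)$, and it omits $v$. So Koebe's theorem bounds the squared Euclidean length of $a$ by $C\area_v(B_a)$. The sets $B_a$ are disjoint, and they lie in the set $Z_n$ of Proposition \ref{prop:area}, applied with all $f_i=f$. Hence
\[
\sum_{a\in A(e^*)}|\pi(a)|^2\leq C\area_v(Z_n)\leq C\lambda^n.\qedhere
\]
\end{proof}

\subsection{Rigidity}

\begin{proposition}\label{prop:rigidity}
Let $g$ and $\widetilde g$ be realizations of $F$ of bounded geometry, with markings $\varphi$ and $\widetilde\varphi$. Then the affine maps conjugating $g$ to $\widetilde g$ include one that agrees with $\widetilde\varphi\circ\varphi^{-1}$ on $\varphi(V)$.
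\end{proposition}

\begin{proof}
Let $(X,f)$ and $(\widetilde X,\widetilde f)$ be the corresponding framed surfaces and maps. Choose a $(K,r)$-map $h_0\colon X\to\widetilde X$ by Proposition \ref{prop:model}. Lifting gives $K$-quasiconformal maps $h_j$, all fixing $V$, with $\widetilde f\circ h_{j+1}=h_j\circ f$. After decreasing $r$ if necessary, the Beltrami coefficient of $h_j$ is supported on the set $Z_j$ of Proposition \ref{prop:area}. So it tends to zero in measure. By (F2), every limit of $(h_j)$ is a conformal isomorphism fixing $V$. There is only one such map $h$. Thus $h_j\to h$, and $\widetilde f\circ h=h\circ f$.
\end{proof}

\subsection{Convergence of the algorithm}
Fix distinct points $v_0,v_1\in V$. When $X_j$ is parabolic, let $\varphi_j\colon X_j\to\C$ be the conformal isomorphism with $\varphi_j(v_0)=0$ and $\varphi_j(v_1)=1$.

\begin{proposition}\label{prop:existence}
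Assume condition (2) of Main Theorem \ref{thm:A}. Then every $X_j$ is parabolic. The meromorphic functions $g_j=\varphi_j\circ F\circ\varphi_{j+1}^{-1}$ converge locally uniformly, in the spherical metric, to a realization of $F$ of bounded geometry.
\end{proposition}

\begin{proof}
By Propositions \ref{prop:first} and \ref{prop:model}, there is a $(K_0,r_0)$-map $h_0\colon X_0\to X_1$. Its successive lifts are $(K_0,r_j)$-maps $h_j\colon X_j\to X_{j+1}$ with $r_j=\min(1,2^jr_0)$. By induction, all the $X_j$ are defined and parabolic.

\begin{claim1}
There are $(K,r)$-maps $\chi_j\colon M\to X_j$, with $K$ and $r\leq r_0$ independent of $j$.
\end{claim1}

\begin{proof}[Proof of Claim 1]
Choose $n$ and a projection $\pi\colon\Gamma_n\to\Gamma$ with $\theta=\E(\pi)<1$. Starting from $u_M$, Proposition \ref{prop:pullback} produces admissible maps $u_i$ on $X_{in}$ such that
\[
\sup_cI_c(u_{i+1})\leq\theta\sup_cI_c(u_i)+C.
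\]
These suprema are therefore bounded. By Lemma \ref{lem:length}, the surfaces $X_{in}$ are uniformly bounded. Every $X_j$ is the image of one of them under a $(K_0^n,r_0)$-map. Now use both parts of Proposition \ref{prop:model}.
\end{proof}

The maps $A_j=\varphi_j\circ\chi_j\colon M\to\C$ are $K$-quasiconformal and normalized, so they form a precompact family.

\begin{claim2}
The maps $H_j=\varphi_{j+1}\circ h_j\circ\varphi_j^{-1}$ converge to the identity uniformly on $\Ch$.
\end{claim2}

\begin{proof}[Proof of Claim 2]
The Beltrami coefficient of $h_j$ is supported on the set $Z_j$ of Proposition \ref{prop:area}, and $\area_{v_0}(Z_j)\to0$. Since $(A_j)$ is precompact and $\chi_j$ respects the charts near $v_0$, the M\"obius maps from the $v_0$-coordinate of $X_j$ to the coordinate $\varphi_j$ lie in a compact set. So the spherical area of $\varphi_j(Z_j)$ tends to zero. The maps $H_j$ are $K_0$-quasiconformal and fix $0,1,\infty$, and the claim follows from (F2).
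\end{proof}

Let $\widehat\chi_j\colon X_1\to X_{j+1}$ be the lift of $\chi_j$, and put $B_j=\varphi_{j+1}\circ\widehat\chi_j$. These maps are also $K$-quasiconformal and normalized, and $g_j=A_j\circ F\circ B_j^{-1}$. Consider any subsequence along which $A_j\to A$ and $B_j\to B$. Along it, $g_j$ converges to $g=A\circ F\circ B^{-1}$, which is therefore meromorphic.

\begin{claim3}
The function $g$ is a realization of $F$ of bounded geometry.
\end{claim3}

\begin{proof}[Proof of Claim 3]
Both $H_j\circ A_j$ and $B_j$ are isotopic to $\varphi_{j+1}$. By Claim 2, $A^{-1}\circ B$ is a uniform limit on $\S^2$ of homeomorphisms isotopic to the identity. So it fixes $V$ and the homotopy class of every closed curve in $\R^2\setminus V$. By (F1), $A$ and $B$ are isotopic, and $g$ realizes $F$.

Pass to a further subsequence so that, for every $v$, the charts of $X_j$ composed with $\varphi_j$ converge. The limits are univalent, since on $\D_r$ they agree up to rotation with the charts of $M$ composed with $A$. They have disjoint images, so they form a frame. For this frame $A$ defines a $(K,r)$-map, and the limit surface is bounded by Proposition \ref{prop:model}.

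For large $j$ we have $r_j=1$, so $h_j$ carries the frame of $X_j$ to that of $X_{j+1}$, up to rotations. By Claim 2, the two frames have the same limit disks. Hence \eqref{eq:frame} gives \eqref{eq:trap} in the limit.
\end{proof}

All these limits are normalized at $v_0$ and $v_1$, so they coincide by Proposition \ref{prop:rigidity}. Thus the whole sequence $(g_j)$ converges.
\end{proof}

Propositions \ref{prop:necessity}, \ref{prop:rigidity} and \ref{prop:existence} together prove Main Theorem \ref{thm:A}.

\section{Critically fixed maps and their approximations}\label{sec:fixed}

\subsection{Blowing up an infinite graph}
Thicken each edge $e$ of a cellulation $G$ to a closed bigon $L_e$ with the same endpoints. We choose the bigons to be locally finite and to meet only at vertices. Define $F_G$ to fix $V$ and to map homeomorphically
\begin{itemize}
\item each of the two sides of $L_e$ onto $e$;
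\item the interior of $L_e$ onto $\S^2\setminus e$;
\item each component of the complement of the bigons onto the face of $G$ containing it.
\end{itemize}
After increasing $\Delta$ by one, $F_G$ is a Thurston map over $G$. Its critical set is $V$, and $\deg(F_G,v)=\deg_G(v)+1$.

The graph $\Gamma_1$ has one vertex outside the bigons in each face of $G$. For each edge $e$, it has two edges crossing the sides of $L_e$, both lifts of $e^*$. The rest of $\Gamma_1$ lies inside the bigons. Define $\pi$ by collapsing the part inside $L_e$ to the midpoint of $e^*$, and by mapping the two crossing edges onto the two halves of $e^*$. The interior of $L_e$ contains no marked point, so $\pi$ is a projection. Its energy is $2\cdot(1/2)^2=1/2$. For this projection, inequality \eqref{eq:pullback} involves a single edge of $\Gamma$:
\begin{equation}\label{eq:edgewise}
I_c(u')\leq\tfrac12I_c(u)+C.
\end{equation}

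\begin{proposition}\label{prop:automatic}
Every meromorphic realization of $F_G$ has bounded geometry, with a bound $L$ that depends only on $\Delta$.
\end{proposition}

\begin{proof}
Let $X$ and $f$ be as in Definition \ref{def:realization}. Each $v\in V$ is a superattracting fixed point of $f$, of some local degree $k$, and its basin contains no other point of $V$. By Definition \ref{def:thurston}, the local inverse B\"ottcher map extends by repeated pullback to a conformal embedding $b_v\colon\D\to X$ with $f(b_v(z))=b_v(z^k)$.

Put $\beta_v(z)=b_v(tz)$, where $t^{k-1}=1/2$. These charts have disjoint images and satisfy $f(\beta_v(z))=\beta_v(z^k/2)$. So \eqref{eq:trap} holds, and the framed surface $X$ is its own pullback under $f$.

The disks $D_v(1/2)$ are locally finite. Hence there is a diffeomorphism $X^\circ\to M^\circ$, in the isotopy class of the identity, that respects the charts on the boundary. Composing it with $u_M$ gives a proper admissible map $u_0$ on $X$. Each $I_c(u_0)$ is finite, although these numbers need not be bounded. Applying \eqref{eq:edgewise} repeatedly to $f$, we obtain admissible maps $u_j$ on $X$ with
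\[
I_c(u_j)\leq2^{-j}I_c(u_0)+2C.
\]
Fix $e$, apply Lemma \ref{lem:length} to $u_j$, and let $j\to\infty$. This gives $\ell_X(e)\leq8C+4$.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{thm:B}]
We have $\E_1(F_G)\leq1/2$. By Main Theorem \ref{thm:A}, $F_G$ has a realization of bounded geometry if and only if $G$ is recurrent, and that realization is unique. By Proposition \ref{prop:automatic}, there are no others.
\end{proof}

\begin{example}
By Proposition \ref{prop:rigidity}, the orientation-preserving symmetries of a recurrent cellulation act by affine maps commuting with its realization $g$. For the square grid, we may therefore take the critical set to be $\Z+i\Z$, and the poles are then the midpoints of the edges. Comparing zeros and poles gives $g'=c/(\wp^2-\wp(1/2)^2)$ for a constant $c$, where $\wp$ is the Weierstrass function of this lattice.
\end{example}

\subsection{Dynamical approximations}
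Exhaust $\R^2$ by closed Jordan domains $R_j$ that are unions of faces of $G$. Extend $G\cap R_j$ to a finite cellulation $G_j$ of $\S^2$, with vertex set $V_j$ and a bound $\Delta$ independent of $j$. For instance, fill the complement of $R_j$ by concentric cycles joined by radial edges, each cycle about half as long as the previous one. We choose the blow-up $F_j$ of $G_j$ to agree with $F=F_G$ on any given compact set once $j$ is large.

Each $F_j$ is Thurston equivalent to a critically fixed rational map \cite{PT,CGNPP}. The proofs of Propositions \ref{prop:model}, \ref{prop:pullback}, \ref{prop:automatic} and Lemma \ref{lem:length} apply unchanged to cellulations of the sphere, and their constants do not involve the number of vertices.

\begin{proof}[Proof of Main Theorem \ref{thm:C}]
Let $M_j$ be the polygonal structure of $G_j$. By the preceding remarks, the rational map equivalent to $F_j$ can be written as
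\[
g_j=A_j\circ F_j\circ B_j^{-1}.
\]
Here $A_j\colon M_j\to\Ch$ and $B_j\colon F_j^*M_j\to\Ch$ are isotopic relative to $V_j$ and $K$-quasiconformal, with $K$ independent of $j$. Conjugating $g_j$, we normalize $A_j$, and hence $B_j$, at three fixed points of $V$.

On each compact subset of $\R^2$ we have $M_j=M$ for large $j$. On each compact subset of $\R^2\setminus F^{-1}(\infty)$ we likewise have $F_j^*M_j=F^*M$. By (F2), along a subsequence $A_j$ converges to a quasiconformal embedding $A$ of $M$. Similarly, $B_j$ converges to a quasiconformal embedding $B$ of $F^*M$ minus the poles, and $B$ extends across these isolated points.

Both $M$ and $F^*M$ are parabolic, by \eqref{eq:type} and Proposition \ref{prop:first}. So $A$ and $B$ each omit exactly one point, and they extend to homeomorphisms $\S^2\to\Ch$. The convergence is uniform on $\S^2$, since each exceptional point is enclosed by arbitrarily small Jordan curves on which it is uniform. As $A=B$ on $V$, also $A(\infty)=B(\infty)$. After a M\"obius conjugation this point is $\infty$. Thus $g_j$ converges locally uniformly on $\C$ to the meromorphic function $A\circ F\circ B^{-1}$.

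Let $\gamma$ be a closed curve in $\R^2\setminus V$. For large $j$, the curves $\gamma$ and $A^{-1}B(\gamma)$ are homotopic in $\S^2\setminus V_j$. Both lie in a fixed Jordan domain $R$, whose complement contains at least two points of $V_j$. So they are already homotopic in $R\setminus V$. By (F1), $A$ and $B$ are isotopic, and the limit realizes $F$. By Main Theorem \ref{thm:B}, it equals $g$ after an affine conjugation.

Finally, for $v\in V$ and large $j$, the point $A_j(v)$ is a fixed critical point of $g_j$ of local degree $\deg_G(v)+1$, and $A_j(v)\to A(v)$.
\end{proof}

\end{document}
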